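\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{example}[definition]{Example}

\newcommand{\CSP}{\ensuremath{\textsc{CSP}}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\Occ}{\mathrm{Occ}}
\newcommand{\Rec}{\mathrm{Rec}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\head}[1]{\medskip\noindent\underline{{\bf #1}}}

\begin{document}
\title{A Treewidth Dichotomy for Constraint Satisfaction\\ via Universal Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The {\em constraint satisfaction problem} over a constraint language $\Gamma$ with $d$ domain elements ($\CSP(\Gamma)$) can be solved by dynamic programming in $O^*(d^w)$ time on instances of treewidth $w$. In this paper we determine, for every finite-domain language, whether this algorithm is optimal. After the usual reduction to a core, the answer depends only on whether $\Gamma$ has an idempotent polymorphism that is not a projection. If it has none, then the base $d$ cannot be improved unless the {\em primal pathwidth strong exponential-time hypothesis} is false. Our main result is the converse: one such polymorphism, of any kind, yields a deterministic algorithm running in $O^*((d-1)^w)$ time. This algorithm is unconditional, it assumes nothing about the unary relations in $\Gamma$, and its base is best possible in general. The dichotomy was open even for graph homomorphism problems, where it was known only under a conjecture on projective graphs. It also gives the exact optimal base for every language over three elements, and an analogous dichotomy, in terms of the number of variables, for infinite languages closed under primitive positive definitions.
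\end{abstract}

\section{Introduction}
The {\em constraint satisfaction problem} over a constraint language $\Gamma$ ($\CSP(\Gamma)$) asks whether a given set of constraints, each using a relation from $\Gamma$, can be satisfied simultaneously. Bulatov~\cite{bulatov} and Zhuk~\cite{zhuk} proved that over a finite domain this problem is either tractable or NP-complete. The borderline is drawn by the {\em polymorphisms} of $\Gamma$, the operations that preserve its relations. Their theorem does not distinguish between the NP-complete cases, and one would like to know how the running time depends on $\Gamma$ in these cases as well.

Jonsson, Lagerkvist and Roy~\cite{jlr} studied this question through the infimum ${\sf T}(\Gamma)$ of all $c$ such that $\CSP(\Gamma)$ is solvable in time $2^{cn}$ on instances with $n$ variables. They related the positivity of ${\sf T}(\Gamma)$ to the {\em exponential-time hypothesis} (ETH), and identified an easiest NP-complete problem among the languages containing all unary relations. Lagerkvist and Wahlstr\"om~\cite{lw} considered the other end of the scale, and asked which languages admit an exponential improvement over exhaustive search. Recent preprints report that the ETH is false (see~\cite{openai}, and~\cite{majdoddin} for an account of a second algorithm). Our results do not depend on these preprints, but they imply that ${\sf T}(\Gamma)=0$ for every finite $\Gamma$ over a finite domain, so that ${\sf T}$ separates no two such languages.

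The question keeps its meaning if we replace the number of variables by the {\em treewidth} of the instance. Given a tree decomposition of width $w$, dynamic programming solves any instance over a $d$-element domain in $O^*(d^w)$ time, where $O^*$ hides polynomial factors. We therefore let
\[
{\sf B}(\Gamma)=\inf\{c\ge 1\mid \CSP(\Gamma)\text{ is solvable in } O^*(c^w)\text{ time}\}.
\]
Lower bounds on ${\sf B}(\Gamma)$ can be based on the {\em primal pathwidth strong exponential-time hypothesis} (pw-SETH) of Lampis~\cite{lampis}. It follows from the assumption that CNF-SAT with unbounded clause length has no $O^*((2-\varepsilon)^n)$ algorithm, and the refutations of the ETH leave both assumptions standing~\cite{gmoprz}.

Tight bounds are known for several families of languages. Lokshtanov et al.~\cite{lms} showed that dynamic programming is optimal for $d$-colouring with $d\ge 3$. Egri et al.~\cite{emr} and Okrasa et al.~\cite{opr} found the optimal base for list homomorphism problems to undirected graphs. Greilhuber et al.~\cite{gmoprz} recently did so for valued CSPs in which all lists are available and all other cost functions are finite-valued. The last three results rely on lists, i.e., on the presence of every unary relation. Less is known without lists. Okrasa and Rz\k{a}\.zewski~\cite{or} proved that dynamic programming is optimal for homomorphisms to a {\em projective} core graph, one whose only idempotent polymorphisms are the projections. They also observed that it is not optimal when the core is a non-trivial direct product. For connected cores on at least three vertices they conjectured, following Larose and Tardif~\cite{lt}, that these two cases are exhaustive; see~\cite{bcl} for partial results. Thus, even for a single symmetric binary relation, the languages for which dynamic programming is optimal had not been identified.

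We identify them for all finite-domain languages. It suffices to consider {\em cores}, and for a finite core $\Gamma$ over $d\ge2$ elements we prove that
\[
{\sf B}(\Gamma)=d\ \text{ if $\Gamma$ is projective (assuming the pw-SETH)},\qquad
{\sf B}(\Gamma)\le d-1\ \text{ otherwise.}
\]
The first half, which we treat in Section~\ref{sec:lower}, follows by standard arguments. The second half is our main contribution and occupies Section~\ref{sec:upper}. It shows that {\em every} non-trivial idempotent polymorphism has algorithmic value, including those that are far too weak to give tractability. For graphs it gives the dichotomy without any appeal to the conjecture above. It also determines ${\sf B}(\Gamma)$ for all languages over three elements and, since it applies to infinite languages, it tells us which co-clones admit an exponential improvement over exhaustive search. We do not determine ${\sf B}(\Gamma)$ for all non-projective languages over larger domains, and we return to this problem in Section~\ref{sec:conclusion}.

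The main obstacle is that a polymorphism only combines solutions that we already have. An NP-complete instance may have a unique solution, and then closure of the solution set says nothing. Moreover, the structure theory behind the CSP dichotomy theorem is largely developed for algebras with a Taylor operation, which we do not have. Our approach is to work with solutions of relaxed instances, in which some occurrences of a variable are allowed to disagree with the variable. Combining a known relaxed solution with an unknown true solution gives a new relaxed solution. Under suitable conditions this new solution lies in a known product of proper subsets of the domain, which we can search in $O^*((d-1)^w)$ time. If the search fails, then we learn something about all true solutions. If it succeeds, then we are closer to tightening the relaxation. This method breaks down when the polymorphism acts by permutations. In that case we instead compress the dynamic programming tables with the help of permutation groups. The algorithms use no structure theory beyond Rosenberg's theorem on minimal clones.

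\section{Preliminaries}
\label{sec:prelim}

\head{Relations and polymorphisms.}
Throughout, $D$ is a finite set with $d\ge2$ elements, and $N=d!$. A {\em constraint language} $\Gamma$ is a set of relations over $D$. Operations are applied to tuples coordinatewise, and $f$ is a {\em polymorphism} of $\Gamma$ if every relation in $\Gamma$ is closed under $f$. We write $\Inv(f)$ for the set of all relations closed under $f$. These relations are also closed under every operation in the {\em clone} generated by $f$, i.e., every operation obtained by composing $f$ and projections. An operation is {\em idempotent} if $f(x,\dots,x)=x$ for all $x$. A relation is {\em primitive positive definable} (pp-definable) over $\Gamma$ if it can be defined from $\Gamma$ and equality by conjunction and existential quantification. A {\em co-clone} is a language closed under pp-definitions.

\begin{theorem}[\cite{bkkr,geiger}]\label{thm:galois}
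A non-empty relation is pp-definable over $\Gamma$ if and only if it is closed under all polymorphisms of $\Gamma$.
\end{theorem}

\head{The constraint satisfaction problem and treewidth.}
An instance of $\CSP(\Gamma)$ consists of a set $V$ of variables and a set of constraints $R(v_1,\dots,v_r)$ with $R\in\Gamma$. Each relation is given by listing its tuples. The question is whether there is a {\em solution}, a map $V\to D$ satisfying all constraints. Two variables are adjacent in the {\em primal graph} if they occur in a common constraint. A {\em tree decomposition} assigns a {\em bag} of variables to each node of a tree, such that the variables of each constraint lie in some bag and the bags containing a given variable form a non-empty subtree. Its {\em width} $w$ is the largest bag size minus one. It is a {\em path decomposition} if the tree is a path. A decomposition is always part of the input, and $O^*$ hides factors polynomial in the input size. The standard algorithm gives the following.

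\begin{lemma}\label{lem:dp}
Given an instance with arbitrary relations, and a list of at most $q$ permitted values for each variable, we can find a solution respecting the lists, or decide that there is none, in $O^*(q^w)$ time.
\end{lemma}

\head{Cores and projective factors.}
A language is a {\em core} if all its unary polymorphisms are bijective. If $e$ is a unary polymorphism of $\Gamma$ with smallest image, then $e(\Gamma)$ is a core over $e(D)$, the {\em core of $\Gamma$}. Replacing each relation by its image changes neither satisfiability nor the primal graph. Since the problem is trivial when $|e(D)|=1$, we may restrict our attention to cores with at least two elements.

A language is {\em projective} if all its idempotent polymorphisms are projections. A {\em projective factor} of size $q$ is a surjection $h:A\to\{1,\dots,q\}$, where $A\subseteq D$, with the following property: every idempotent polymorphism $f$ preserves $A$ and has an argument $i$ such that $h(f(a_1,\dots,a_k))=h(a_i)$ for all $a_1,\dots,a_k\in A$. We let $s(\Gamma)$ be the largest size of a projective factor, so $s(\Gamma)=d$ exactly when $\Gamma$ is projective. The algorithmic half of the CSP dichotomy theorem reads as follows.

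\begin{theorem}[\cite{bulatov,zhuk}; see~\cite{bjk} for this formulation]\label{thm:bz}
If $\Gamma$ is a finite core with $s(\Gamma)=1$, then $\CSP(\Gamma)$ is solvable in polynomial time.
\end{theorem}

\head{Minimal clones.}
A {\em majority operation} satisfies $f(x,x,y)=f(x,y,x)=f(y,x,x)=x$. A {\em semiprojection} is an operation of arity $k\ge3$, not a projection, such that $f(x_1,\dots,x_k)=x_1$ whenever two of the arguments are equal.

\begin{theorem}[Rosenberg~\cite{rosenberg}]\label{thm:rosenberg}
The clone generated by an idempotent operation on $D$ that is not a projection contains a binary operation that is not a projection, a majority operation, a semiprojection, or the operation $x+y+z$ of an elementary abelian $2$-group on $D$.
\end{theorem}

A semiprojection has arity at most $d$, so it is decidable whether a finite language is projective.

\head{Complexity assumptions.}
The {\em pw-SETH}~\cite{lampis} states that there is no $\varepsilon>0$ such that 3-SAT, given with a path decomposition of width $w$, is solvable in $O^*((2-\varepsilon)^w)$ time. The {\em CNF-SETH} states that there is no $\varepsilon>0$ such that satisfiability of arbitrary CNF formulas with $n$ variables is decidable in $O^*((2-\varepsilon)^n)$ time. We use these assumptions only for lower bounds.

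\section{Lower Bounds from Projective Factors}
\label{sec:lower}
A projective factor of size $q$ lets us express every relation over $q$ values by a gadget of constant size. Such gadgets change the width of an instance by only an additive constant. The following theorem therefore results from combining the usual algebraic reductions~\cite{bjk} with the block encodings of~\cite{lms,lampis}. For projective graphs it is essentially due to Okrasa and Rz\k{a}\.zewski~\cite{or}. A proof can be found in Appendix~\ref{app:lower}.

\begin{theorem}\label{thm:lower}
Let $\Gamma$ be a finite core with $q=s(\Gamma)\ge2$, and let $0<\varepsilon\le 1$. Unless the pw-SETH is false, $\CSP(\Gamma)$ is not solvable in $O^*((q-\varepsilon)^w)$ time, even on path decompositions.
\end{theorem}

In particular, dynamic programming is optimal for projective cores. The next example shows that $d-1$ is the best base we can hope for when all we know is that the core is not projective.

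\begin{example}\label{ex:tight}
Let $D=\{1,\dots,d\}$ with $d\ge3$. Let $\Gamma$ consist of $\{(d)\}$ and all relations of arity at most three over $\{1,\dots,d-1\}$. This language is a core. It is preserved by the binary operation that maps $(d,1)$ to $1$ and otherwise returns its first argument, so it is not projective. Its polymorphisms act as projections on $\{1,\dots,d-1\}$, so $s(\Gamma)=d-1$.
\end{example}

\section{Faster Algorithms for Non-Projective Languages}
\label{sec:upper}
We now prove that $\CSP(\Inv(f))$ is solvable in $O^*((d-1)^w)$ time whenever $f$ is idempotent and not a projection. In Section~\ref{sec:types} we reduce this to five types of operations. One type is handled in Section~\ref{sec:permuting}, and the other four in Section~\ref{sec:relaxed}. We then derive the dichotomy in Section~\ref{sec:dichotomy}.

\subsection{Five Types of Operations}
\label{sec:types}
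A {\em translation} of a $k$-ary operation $f$ is a map $x\mapsto f(x,a_2,\dots,a_k)$ with $a_2,\dots,a_k\in D$. We write binary operations multiplicatively, and let $e_y$ denote the translation $x\mapsto xy$. Let $M$ be the monoid generated by the maps $e_y$ under composition. An element $a$ is {\em recurrent} if for every $m\in M$ there is an $m'\in M$ with $m'(m(a))=a$. The set $\Rec$ of recurrent elements is the union of the sink components of the digraph with arcs $x\to xy$. It is therefore closed under $M$, and every element can be mapped into it. Treating the elements one at a time, we obtain a single $m_0\in M$ with $m_0(D)\subseteq\Rec$.

\begin{definition}\label{def:types}
An idempotent operation $f$ of arity $k\ge2$ is
\begin{enumerate}
\item {\em permuting} if all its translations are bijective and one of them is not the identity,
\item {\em pinning} if $k\ge3$, some translation is not bijective, and $f(x_1,\dots,x_k)=x_1$ whenever $x_1\in\{x_2,x_3\}$,
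\item {\em merging} if $k=2$, some translation is not bijective, and $e_y=e_{y'}$ for some $y\ne y'$,
\item {\em sinking} if $k=2$ and there is exactly one recurrent element, and
\item {\em retracting} if $k=2$ and there are a set $E\subseteq D$ and a recurrent element $b$ such that
\[
ED\subseteq E,\qquad Db\subseteq E,\qquad Db\ne D,\qquad xD\ne D\text{ for all }x\in E.
\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:types}
The clone generated by an idempotent operation that is not a projection contains an operation of one of these five types.
\end{lemma}

\begin{proof}
The operation $x+y+z$ is permuting, a majority operation is pinning, and a semiprojection is permuting or pinning. By Theorem~\ref{thm:rosenberg} we may thus assume that the clone contains a binary operation that is not a projection. Suppose that it contains no operation of the five types.

For a binary operation $t$, let $U(t)$ be the set of all $y$ such that $x\mapsto t(x,y)$ is bijective. Let $t^{\op}(x,y)=t(y,x)$, and let $t^*(x,y)$ be the result of applying $x\mapsto t(x,y)$ to $x$ exactly $N$ times. Both operations belong to the clone generated by $t$. Since $N=d!$, we have $t^*(t^*(x,y),y)=t^*(x,y)$. The translation of $t^*$ by $y$ is the identity if $y\in U(t)$, and is not bijective otherwise.

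We claim that $|U(t)|=|U(t^{\op})|=1$ for every binary $t$ in the clone that is not a projection. If $U(t)=D$ then $t$ is permuting, and if $2\le|U(t)|<d$ then $t^*$ is merging. Hence $|U(t)|\le1$. Assume next that $U(t^{\op})=\emptyset$, i.e., that $xD\ne D$ for all $x$. If some recurrent $b$ lies outside $U(t)$, then $t$ is retracting with $E=D$. Otherwise there is only one recurrent element, and $t$ is sinking. Hence $U(t^{\op})\ne\emptyset$. Applying both conclusions also to $t^{\op}$ proves the claim.

Now fix such a $t$, let $U(t^{\op})=\{\iota\}$, and let $t_1=((t^{\op})^*)^{\op}$. Then $t_1(\iota,y)=y$ for all $y$, while $y\mapsto t_1(x,y)$ is not bijective for $x\ne\iota$. Thus $t_1$ is not a projection, and $U(t_1)=\{\iota'\}$ for some $\iota'$. Write $xy=t_1^*(x,y)$. We have $\iota y=y$ and $x\iota'=x$ for all $x$ and $y$, so $\iota=\iota\iota'=\iota'$ is a two-sided unit. If $xy=\iota$, then $y=\iota y=(xy)y=xy=\iota$, and consequently $x=\iota$. It follows that $E=D\setminus\{\iota\}$ satisfies $ED\cup DE\subseteq E$. Being non-empty and closed under translations, $E$ contains a recurrent element $b$. But then $t_1^*$ is retracting, a contradiction.
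\end{proof}

\subsection{Permuting Operations}
\label{sec:permuting}
For a permuting operation we keep the tables of the dynamic program, but store them up to symmetry. The method is modelled on the compact representations of Bulatov and Dalmau~\cite{bd}, with a permutation group in place of their Mal'tsev operation.

Fix a linear order on $D$. A subgroup $H$ of $\Sym(D)^\ell$ acts coordinatewise on $D^\ell$, and hence on the prefixes of its tuples. We say that a prefix is {\em $H$-minimal} if it is lexicographically least in its orbit. Every initial segment of an $H$-minimal prefix is $H$-minimal. Groups are given by generators and regarded as permutation groups on $\ell d$ points, so orbits, point stabilisers and their coset representatives can be computed in time polynomial in $\ell$~\cite{fhl}. In particular, we can find an element of $H$ that maps a given prefix to an $H$-minimal one: minimise the first entry, pass to the stabiliser of its value, and continue with the next entry.

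A {\em prefix oracle} for $R\subseteq D^m$ takes $\alpha\in D^i$, $0\le i\le m$, and either returns a tuple of $R$ beginning with $\alpha$ or reports that there is none.

\begin{lemma}\label{lem:intersection}
Let $f$ be permuting, and suppose that we have prefix oracles for $m$-ary relations $R,R'\in\Inv(f)$. With $(d-1)^m m^{O(1)}$ time and oracle calls we can build a data structure that answers prefix queries for $R\cap R'$ in time $m^{O(1)}$, without further oracle calls.
\end{lemma}

\begin{proof}
Let $Q_j\subseteq D^{2m}$ be the set of pairs $(x,x')\in R\times R'$ that agree in their first $j$ entries. This set is closed under $f$. By the {\em $j$-prefix} of $(x,x')$ we mean the first $j$ entries of $x$. For $j=0,\dots,m$ we compute a group $H\le\Sym(D)^{2m}$ and a set $Z\subseteq Q_j$ such that
\begin{enumerate}
\item[(a)] $H$ preserves $Q_j$, and each element of $Q_j$ has the same $j$-prefix as some element of $HZ$, and
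\item[(b)] the $j$-prefixes of the elements of $Z$ are distinct and $H$-minimal, and $|Z|\le(d-1)^j$.
\end{enumerate}
For $j=0$ we take the trivial group and one element of $R\times R'$, if there is one. Suppose that we have $H$ and $Z$ for some $j<m$.

We first obtain (a) for $j+1$. For each $j$-prefix $\alpha$ of an element of $Z$ and all $a,a'\in D$, ask for $x\in R$ beginning with $\alpha a$ and $x'\in R'$ beginning with $\alpha a'$. Whenever both exist, put $(x,x')$ into a set $Z_1\subseteq Q_j$. Let $H'$ consist of the elements of $H$ that act trivially on entry $j+1$ of both halves. This subgroup preserves $Q_{j+1}$ and has index at most $N^2$. Choose a set $G$ of coset representatives, so that $H=H'G$, and let $Z'=GZ_1\cap Q_{j+1}$. Then $|Z'|\le d^2N^2|Z|$.

To verify (a) for $H'$ and $Z'$, let $z\in Q_{j+1}$. There is an $h\in H$ such that $h^{-1}z\in Q_j$ has the same $j$-prefix as an element of $Z$. Some $z_1\in Z_1$ then agrees with $h^{-1}z$ in the first $j+1$ entries of both halves. Thus $hz_1$ agrees with $z$ in these entries, and $hz_1\in Q_{j+1}$. Writing $h=h'g$ with $h'\in H'$ and $g\in G$, we get $gz_1\in Z'$, as required.

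We next obtain (b). Move each element of $Z'$ within its $H'$-orbit so that its $(j+1)$-prefix becomes $H'$-minimal, and keep one element for each prefix. This maintains (a). If more than $(d-1)^{j+1}$ elements remain, then the tree of their $(j+1)$-prefixes has a node with $d$ children. That is, there is an $\alpha$ of length at most $j$ such that, for every $a\in D$, some $z_a\in Z'$ begins with $\alpha a$. Choose $c,a_2,\dots,a_k$ with $c'=f(c,a_2,\dots,a_k)\ne c$. The map
\[
z\mapsto f(z,z_{a_2},\dots,z_{a_k})
\]
belongs to $\Sym(D)^{2m}$ and preserves $Q_{j+1}$. By idempotence it sends $\alpha c$ to $\alpha c'$. These two prefixes are distinct and $H'$-minimal, so the map does not belong to $H'$. We add it to the generators of $H'$ and minimise again. Each such addition at least doubles the order of $H'$, which is at most $N^{2m}$. Hence (b) holds after $O(m)$ repetitions.

Finally, let $H$ and $Z$ be the result for $j=m$, and store $Z$ in sorted order. To answer a query $\alpha$, find $h\in H$ such that $h\alpha$ is $H$-minimal, and look for $z\in Z$ beginning with $h\alpha$. If there is one, return the first half of $h^{-1}z$. This is correct: by (a) and (b), if $x\in R\cap R'$ begins with $\alpha$, then the $H$-minimal element of the orbit of $x$ is the first half of an element of $Z$, and it begins with $h\alpha$.
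\end{proof}

\begin{lemma}\label{lem:permuting}
If $f$ is permuting, then $\CSP(\Inv(f))$ is solvable in $O^*((d-1)^w)$ time.
\end{lemma}

\begin{proof}
Root the decomposition, and assign each constraint to a node whose bag contains its variables. Order the variables by the depth of the highest bag containing them, breaking ties arbitrarily. For a node $\tau$ with bag $\beta_\tau$, let $R_\tau$ be the set of assignments to $\beta_\tau$ that extend to a solution of the constraints assigned to the subtree of $\tau$. We build prefix oracles for these relations from the leaves upwards.

The relation $R_\tau$ is an intersection of relations in $\Inv(f)$. There is one for each constraint assigned to $\tau$, and its prefix oracle simply scans the tuples of the constraint. There is also one for each child $\sigma$, consisting of the assignments to $\beta_\tau$ that agree with some element of $R_\sigma$ on $\beta_\sigma\cap\beta_\tau$. By our choice of order, $\beta_\sigma\cap\beta_\tau$ is an initial segment of $\beta_\sigma$. A prefix of an assignment to $\beta_\tau$ therefore induces a prefix of an assignment to $\beta_\sigma$, and one query to $R_\sigma$ answers a query to this relation. We intersect the relations one at a time using Lemma~\ref{lem:intersection} with $m\le w+1$. The instance is satisfiable if and only if the relation at the root is non-empty.
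\end{proof}

\subsection{Operations with a Non-Bijective Translation}
\label{sec:relaxed}
For the remaining four types we solve an instance by polynomially many applications of Lemma~\ref{lem:dp} with $q=d-1$. The merging case is a direct use of the retraction technique of Mar\'oti~\cite{maroti}, which also appears in Bulatov's algorithm~\cite{bulatov}.

\begin{lemma}\label{lem:merging}
If $f$ is merging, then $\CSP(\Inv(f))$ is solvable in $O^*((d-1)^w)$ time.
\end{lemma}

\begin{proof}
Write $y\sim y'$ if $e_y=e_{y'}$, and choose $b$ such that $e_b$ is not bijective. Replacing every value by its $\sim$-class gives a quotient instance with at most $d-1$ values. For each variable $v$, we look for a solution of the quotient instance that assigns the class of $b$ to $v$. Let $W$ be the set of variables for which there is one. If $v\notin W$, then no solution of the original instance assigns $b$ to $v$.

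A solution of the quotient instance specifies a translation for each variable. On each constraint these translations act as right multiplication by a tuple of its relation, so together they map solutions to solutions. Compose the maps obtained for all $v\in W$, and let $p_v$ be the resulting map at the variable $v$. For $v\in W$ it is not bijective. Hence, if there is a solution, then there is one respecting the lists $p_v(D)$ for $v\in W$ and $D\setminus\{b\}$ for $v\notin W$. One more application of Lemma~\ref{lem:dp} decides this.
\end{proof}

For the other three types we need relaxed instances. Fix an instance of $\CSP(\Inv(f))$. An {\em occurrence} is a pair $o$ consisting of a constraint and one of its argument positions, and $v(o)$ denotes the variable in that position. Let $\Occ$ be the set of occurrences, and call the elements of $V\cup\Occ$ {\em coordinates}.

\begin{definition}
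A {\em configuration} $z$ assigns a value $z[i]\in D$ to every coordinate $i$, such that the occurrences of each constraint receive a tuple from its relation. For $O\subseteq\Occ$, let $S(O)$ be the set of configurations satisfying $z[o]=z[v(o)]$ for all $o\in O$.
\end{definition}

We identify the solutions of the instance with the elements of $S(\Occ)$. Every $S(O)$ is closed under $f$ and contains all solutions.

\begin{lemma}\label{lem:search}
Let $O\subseteq\Occ$, and let $L_i\subseteq D$ be a list for each coordinate $i$, with $|L_v|\le d-1$ for all $v\in V$. In $O^*((d-1)^w)$ time we can find a $z\in S(O)$ with $z[i]\in L_i$ for all $i$, or decide that there is none.
\end{lemma}

\begin{proof}
In each constraint, delete the tuples that violate the lists of its occurrences, and project away the occurrences outside $O$. The given tree decomposition remains valid, so Lemma~\ref{lem:dp} applies. A solution of the new instance extends to the omitted occurrences one constraint at a time.
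\end{proof}

We call an application of this lemma a {\em search}.

\subsubsection{Pinning Operations}
The following argument divides a set of prescribed values between two witnesses, in the manner of Baker and Pixley~\cite{bp}.

\begin{lemma}\label{lem:pinning}
If $f$ is pinning, then $\CSP(\Inv(f))$ is solvable in $O^*((d-1)^w)$ time.
\end{lemma}

\begin{proof}
A {\em pin} is a set of pairs $(i,a)$, where $i$ is a coordinate and $a\in D$. A configuration $z$ {\em matches} the pin if $z[i]=a$ for each of its pairs. A {\em table for $O$} assigns to every pin with at most four pairs either a matching element of $S(O)$ or the symbol $\bot$, where $\bot$ may only be used if no solution matches the pin. A table for $\emptyset$ is computable in polynomial time, since the constraints are then independent. In a table for $\Occ$, the entry of the empty pin solves the instance. It thus suffices to show how to pass from $O$ to $O\cup\{o\}$.

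We first use the table for $O$ to process a pin $\rho$ with at most six pairs: we either find a matching element of $S(O)$, or establish that no solution matches $\rho$. Write $\rho=\rho_2\cup\rho_3$ with $|\rho_2|,|\rho_3|\le3$, and let $\rho_j=\emptyset$ for $4\le j\le k$. Fix $a_2,\dots,a_k$ whose translation is not bijective. For each variable $v$, look up the pins $\rho_j\cup\{(v,a_j)\}$ for $2\le j\le k$. There are two cases.

\smallskip\noindent
{\em Case 1: the entry for some $j$ is $\bot$.} Let $X_v=D\setminus\{a_j\}$. Every solution matching $\rho$ assigns a value in $X_v$ to $v$.

\smallskip\noindent
{\em Case 2: the entries are configurations $y_2,\dots,y_k$.} Let $X_v=D$, and consider the map $z\mapsto f(z,y_2,\dots,y_k)$. It preserves $S(O)$, acts coordinatewise, and is not bijective at $v$. It also preserves the property of matching $\rho$, because for each $(i,a)\in\rho$ we have $y_2[i]=a$ or $y_3[i]=a$.

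\smallskip
Let $p$ be the composition of all maps from Case~2, and let $p_v$ be its action at $v$. Then $|p_v(X_v)|\le d-1$ for every variable $v$. We search $S(O)$ for a configuration that matches $\rho$ and respects the lists $p_v(X_v)$. If a solution $r$ matches $\rho$, then $p(r)$ is such a configuration. Hence, if the search fails, no solution matches $\rho$.

To compute the entry of a pin $\pi$ in the table for $O\cup\{o\}$, we process $\pi\cup\{(v(o),a),(o,a)\}$ for each $a\in D$. Any configuration found belongs to $S(O\cup\{o\})$ and matches $\pi$. If none is found, then no solution matches $\pi$, and we enter $\bot$.
\end{proof}

\subsubsection{Sinking and Retracting Operations}
A binary operation need not be able to hold prescribed values in place, so the last two cases require a different strategy. We maintain sets $X_v\subseteq D$ such that $r[v]\in X_v$ for every solution $r$ and every variable $v$. Initially $X_v=D$, and we always put $X_o=D$ for occurrences $o$. Let $F$ be the set of variables with $X_v=D$.

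The algorithm proceeds in {\em rounds}. A round either decides the instance or {\em refutes} a pair $(u,a)$ with $u\in F$, meaning that it establishes that no solution has $r[u]=a$. In the latter case we set $X_u=D\setminus\{a\}$ and begin a new round from scratch. If $F=\emptyset$, then Lemma~\ref{lem:dp} decides the instance. There are thus at most $|V|+1$ rounds, and it suffices to carry out one round with $F\ne\emptyset$ using polynomially many searches. Note that the sets $X_v$ need not be closed under $f$, and that the configurations we compute need not respect them.

Let $O_0$ be the set of occurrences of variables outside $F$. Membership in $S(O_0)$ does not depend on the values of the variables in $F$.

\begin{lemma}\label{lem:sinking}
If $f$ is sinking, then $\CSP(\Inv(f))$ is solvable in $O^*((d-1)^w)$ time.
\end{lemma}

\begin{proof}
Let $0$ be the recurrent element, so that $0D=\{0\}$ and $m_0(D)=\{0\}$. Search for $z\in S(O_0)$ with the lists $\{0\}$ for $v\in F$ and $X_v$ for $v\notin F$. Any solution would give such a configuration after resetting the variables in $F$ to $0$, so we reject if the search fails. For each occurrence $o\notin O_0$ and each $a\in D$, repeat the search with the additional list $\{a\}$ at $o$. If it fails, then $(v(o),a)$ is refuted. Otherwise, call the result $y^{o,a}$.

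Suppose that nothing is refuted. For each $o\notin O_0$ in turn, multiply $z$ on the right by a sequence of configurations $y^{o,a}$ that acts as $m_0$ at $o$. The product stays in $S(O_0)$, and a coordinate with value $0$ keeps that value. In the end all variables in $F$ and all their occurrences have the value $0$, so $z$ is a solution.
\end{proof}

In the retracting case we cannot prevent a coordinate from moving, but we can bring it back. This rests on a standard property of finite transformation monoids. The {\em rank} of a map is the size of its image.

\begin{lemma}\label{lem:rank}
Let $M'$ be a monoid of maps $D\to D$, and let $q\in M'$ have minimum rank. Then $(q\circ p)^N$ is the identity on $q(D)$ for every $p\in M'$.
\end{lemma}

\begin{proof}
The image of $q\circ p\circ q$ is contained in $q(D)$, and by minimality it equals $q(D)$. Thus $q\circ p$ permutes $q(D)$, and the order of this permutation divides $N$.
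\end{proof}

\begin{lemma}\label{lem:retracting}
If $f$ is retracting, then $\CSP(\Inv(f))$ is solvable in $O^*((d-1)^w)$ time.
\end{lemma}

\begin{proof}
Let $E$ and $b$ be as in Definition~\ref{def:types}, and let $K=\{m(b)\mid m\in M\}$. The set $K$ is closed under $M$, and each of its elements can be mapped to $b$ by an element of $M$. Note that $b=bb\in E$. We call a configuration $z$ {\em good} if $z[v]\in E$ for all $v\in F$. Since $ED\subseteq E$, right multiplication by any configuration preserves goodness.

A {\em word} $p$ is a sequence $y_1,\dots,y_\ell$ of configurations, called its {\em letters}. It acts by $p(z)=(\cdots(zy_1)\cdots)y_\ell$, and we let $p_i\in M$ denote its action at the coordinate $i$. The word is {\em collapsing} if, for every $v\in F$, some letter has the value $b$ at $v$. In that case $p_v(D)\subseteq E$ and $p_v(D)\ne D$ for all $v\in F$.

For $u\in F$, let $\hat u$ consist of $u$ and all its occurrences. We use two kinds of searches, each of which is specified by a pair $(u,a)$ with $u\in F$ and $a\in D$.
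\begin{itemize}
\item A {\em left step} starts from a collapsing word $p$ that maps every solution into $S(O)$. It searches $S(O)$ with the lists $\{p_i(a)\}$ for $i\in\hat u$ and $p_i(X_i)$ for $i\notin\hat u$.
\item A {\em right step} starts from a good $z\in S(O)$. It searches $S(O)$ with the lists $\{z[i]a\}$ for $i\in\hat u$ and $z[i]X_i$ for $i\notin\hat u$.
\end{itemize}
In both cases the list of every variable has size at most $d-1$. For $v\notin F$ this holds since $|X_v|\le d-1$, and for $v\in F$ since $p_v(D)\ne D$, respectively $z[v]D\ne D$. If there is a solution $r$ with $r[u]=a$, then $p(r)$, respectively $zr$, lies in $S(O)$ and respects the lists. A failed step therefore refutes $(u,a)$ and ends the round, and we may assume from now on that all steps succeed.

The result of a step is good. A right step applies $e_a$ to all coordinates in $\hat u$, and some translation to each other coordinate. Hence, by a constant number of right steps {\em at $u$}, we can apply any chosen $m\in M$ to all coordinates in $\hat u$, while each other coordinate is moved by some element of $M$.

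During the round we enlarge $O$ from $O_0$ to $\Occ$, and maintain the following invariant:
\begin{equation}\tag{$*$}
\text{for each $v\in F$ we know a good configuration $y^v\in S(O)$ with $y^v[v]\in K$.}
\end{equation}
To begin, we search $S(O_0)$ with the lists $\{b\}$ for $v\in F$ and $X_v$ for $v\notin F$. If this fails then there is no solution, and otherwise the result serves as $y^v$ for every $v\in F$. Once $O=\Occ$, any $y^v$ is a solution. It remains to show how to pass from $O$ to $O'=O\cup\{o\}$. Let $u=v(o)$, and note that $u\in F$. Let $M'$ be the monoid generated by the translations $e_a$ with $a\in\Rec$.

\smallskip\noindent
{\em Step 1: a collapsing word that acts at $u$ and $o$ by elements of $M'$.} For each $v\in F$, apply $m_0$ to $y^v$ by right steps at $u$. Now $y^v[u]$ and $y^v[o]$ are recurrent, and $y^v[v]$ is still in $K$. Then use right steps at $v$ to obtain $y^v[v]=b$. The values at $u$ and $o$ remain recurrent, since $\Rec$ is closed under $M$. Let $p$ be the word listing the resulting configurations $y^v$ in any order. It is collapsing, it preserves $S(O)$, and $p_u,p_o\in M'$.

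\smallskip\noindent
{\em Step 2: for each $a\in\Rec$, a configuration $x^a\in S(O')$ with $x^a[u]=a$.} Take $q_0\in M$ of minimum rank. Since $a$ is recurrent, there is an $m\in M$ with $m(q_0(a))=a$. Then $q=m\circ q_0$ has minimum rank in $M$, and $a\in q(D)$. Perform a left step with the word $p$ and the pair $(u,a)$, and apply $q$ to the result by right steps at $u$. Then do the following $N-1$ times: multiply the current configuration by the word $p$, and apply $q$ by right steps at $u$. All configurations arising in this way are good and belong to $S(O)$. By Lemma~\ref{lem:rank}, the last one has the value $(q\circ p_i)^N(a)=a$ at both $i=u$ and $i=o$. It therefore belongs to $S(O')$, and we call it $x^a$.

\smallskip\noindent
{\em Step 3: restoring the invariant.} Let $q'$ have minimum rank in $M'$. Write $q'$ as a composition of translations $e_a$ with $a\in\Rec$, and replace each $e_a$ by the letter $x^a$. This gives a word $\bar q$ that acts as $q'$ at both $u$ and $o$. Let $p'$ be the word consisting of $\bar q$, followed by $N$ repetitions of $p$ followed by $\bar q$. It is collapsing, and all its letters lie in $S(O)$. Since $p_u,p_o\in M'$, Lemma~\ref{lem:rank} gives
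\[
p'_u=(q'\circ p_u)^N\circ q'=q'=(q'\circ p_o)^N\circ q'=p'_o.
\]
Hence $p'$ maps every solution into $S(O')$, and can be used for left steps in $S(O')$. For each $v\in F$, we perform such a step with the pair $(v,b)$. The result is a good element of $S(O')$ whose value at $v$ is $p'_v(b)\in K$. This establishes $(*)$ for $O'$.

\smallskip
The three steps use $O(|V|)$ searches and words of length $O(|V|)$. A round thus consists of $O(|V|\cdot|\Occ|)$ searches and a polynomial amount of additional work.
\end{proof}

\subsection{The Dichotomy}
\label{sec:dichotomy}
All five types have now been covered, and we obtain the main result of the paper.

\begin{theorem}\label{thm:main}
Let $f$ be an idempotent operation on $d\ge2$ elements that is not a projection. Then $\CSP(\Inv(f))$ can be solved deterministically in $O^*((d-1)^w)$ time. The degree of the polynomial factor does not depend on $d$ or $f$.
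\end{theorem}

\begin{proof}
By Lemma~\ref{lem:types}, the clone generated by $f$ contains an operation $g$ of one of the five types, and $\Inv(f)\subseteq\Inv(g)$. Apply Lemma~\ref{lem:permuting}, \ref{lem:merging}, \ref{lem:pinning}, \ref{lem:sinking} or~\ref{lem:retracting} to $g$. In each of these algorithms, $d$ and $g$ affect only the coefficients of the polynomial factor.
\end{proof}

Together with Theorem~\ref{thm:lower} this yields the dichotomy.

\begin{theorem}\label{thm:dichotomy}
Assume the pw-SETH, and let $\Gamma$ be a finite core over $d\ge2$ elements. If $\Gamma$ is projective then ${\sf B}(\Gamma)=d$, and otherwise $s(\Gamma)\le{\sf B}(\Gamma)\le d-1$.
\end{theorem}

No core therefore has an optimal base strictly between $d-1$ and $d$, and by Example~\ref{ex:tight} this gap cannot be widened. Taking $\Gamma$ to be a single binary relation settles the question for graphs and digraphs.

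\begin{corollary}
Assume the pw-SETH, and let $H$ be a core graph or digraph on $d\ge2$ vertices. Homomorphism to $H$ is decidable in $O^*((d-\varepsilon)^w)$ time for some $\varepsilon>0$ if and only if $H$ is not projective.
\end{corollary}

The two bounds in Theorem~\ref{thm:dichotomy} coincide when $s(\Gamma)=d-1$, and Theorem~\ref{thm:bz} covers the case $s(\Gamma)=1$. This leaves nothing open over three elements.

\begin{corollary}
Assume the pw-SETH, and let $\Gamma$ be a finite core over $d\ge2$ elements. If $s(\Gamma)\in\{1,d-1,d\}$, and in particular if $d\le3$, then ${\sf B}(\Gamma)=s(\Gamma)$.
\end{corollary}

Finally, Theorem~\ref{thm:main} allows constraints of unbounded arity, and so it also has consequences for the function ${\sf T}$. For an infinite language we define ${\sf T}(\Gamma)$ as the infimum of all $c$ such that $\CSP(\Gamma)$ is solvable in $O^*(2^{cn})$ time. The following is proved in Appendix~\ref{app:coclones}.

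\begin{corollary}\label{cor:coclones}
Let $\Gamma$ be a co-clone over $d\ge2$ elements that is a core. If $\Gamma$ is not projective, then ${\sf T}(\Gamma)\le\log_2(d-1)$. If $\Gamma$ is projective, then ${\sf T}(\Gamma)=\log_2d$ unless the CNF-SETH is false.
\end{corollary}

\section{Concluding Remarks and Future Research}
\label{sec:conclusion}
We have shown that, assuming the pw-SETH, dynamic programming over a tree decomposition is optimal for a finite core if and only if the core is projective. In every other case the base drops by at least one. Two directions for further work suggest themselves.

\smallskip\noindent
{\bf The exact base.} Is ${\sf B}(\Gamma)=s(\Gamma)$ for every finite core? A positive answer would contain both Theorem~\ref{thm:bz} and Theorem~\ref{thm:dichotomy}. Our algorithm cannot simply be iterated, since the lists it produces need not be closed under polymorphisms. The following operation on $\{1,\dots,q\}\cup\{+,-\}$ is a concrete test case. Let $xy=x$ if $x$ is a sign or $x=y$, let $xy=y$ if only $y$ is a sign, and let $xy$ be the sign of $x-y$ if $x$ and $y$ are distinct numbers. Its invariant relations have $s=2$ for every $q$, but already for $q=3$ we do not know an $O^*(2^w)$ algorithm.

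\smallskip\noindent
{\bf Other structural parameters.} The algorithms in Section~\ref{sec:relaxed} use the tree decomposition only through Lemma~\ref{lem:dp}. They are polynomial-time Turing reductions to instances with $d-1$ values per variable, on subgraphs of the original primal graph. They therefore apply to any parameter that does not increase when passing to subgraphs. Is there such a reduction for permuting operations as well?

\begin{thebibliography}{99}
\bibitem{bp} K.~A. Baker and A.~F. Pixley. Polynomial interpolation and the Chinese remainder theorem for algebraic systems. {\em Mathematische Zeitschrift}, 143:165--174, 1975.
\bibitem{bcl} A.~Baril, M.~Couceiro, and V.~Lagerkvist. The fine-grained complexity of graph homomorphism problems: Towards the Okrasa and Rz\k{a}\.zewski conjecture. arXiv:2404.09798, 2024.
\bibitem{bkkr} V.~G. Bodnarchuk, L.~A. Kaluzhnin, V.~N. Kotov, and B.~A. Romov. Galois theory for Post algebras I, II. {\em Cybernetics}, 5, 1969.
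\bibitem{bulatov} A.~Bulatov. A dichotomy theorem for nonuniform CSPs. In {\em Proc. FOCS}, pages 319--330, 2017.
\bibitem{bd} A.~Bulatov and V.~Dalmau. A simple algorithm for Mal'tsev constraints. {\em SIAM Journal on Computing}, 36(1):16--27, 2006.
\bibitem{bjk} A.~Bulatov, P.~Jeavons, and A.~Krokhin. Classifying the complexity of constraints using finite algebras. {\em SIAM Journal on Computing}, 34(3):720--742, 2005.
\bibitem{emr} L.~Egri, D.~Marx, and P.~Rz\k{a}\.zewski. Finding list homomorphisms from bounded-treewidth graphs to reflexive graphs: A complete complexity characterization. In {\em Proc. STACS}, 2018.
\bibitem{fhl} M.~Furst, J.~Hopcroft, and E.~Luks. Polynomial-time algorithms for permutation groups. In {\em Proc. FOCS}, pages 36--41, 1980.
\bibitem{geiger} D.~Geiger. Closed systems of functions and predicates. {\em Pacific Journal of Mathematics}, 27(1):95--100, 1968.
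\bibitem{gmoprz} J.~Greilhuber, D.~Marx, G.~Osipov, M.~Piecyk, P.~Rz\k{a}\.zewski, and S.~\v{Z}ivn\'y. Tight algorithms for conservative finite-valued CSPs parameterized by treewidth. arXiv:2611.16729, 2026.
\bibitem{jlr} P.~Jonsson, V.~Lagerkvist, and B.~Roy. Time complexity of constraint satisfaction via universal algebra. In {\em Proc. MFCS}, 2017.
\bibitem{lw} V.~Lagerkvist and M.~Wahlstr\"om. Which NP-hard SAT and CSP problems admit exponentially improved algorithms? arXiv:1801.09488, 2018.
\bibitem{lampis} M.~Lampis. The primal pathwidth SETH. In {\em Proc. SODA}, 2025. arXiv:2403.07239.
\bibitem{lt} B.~Larose and C.~Tardif. Strongly rigid graphs and projectivity. {\em Multiple-Valued Logic}, 7:339--361, 2001.
\bibitem{lms} D.~Lokshtanov, D.~Marx, and S.~Saurabh. Known algorithms on graphs of bounded treewidth are probably optimal. {\em ACM Transactions on Algorithms}, 14(2), 2018.
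\bibitem{majdoddin} R.~Majdoddin. Lowered crossover points of Anthropic's subexponential 3-SAT algorithm. arXiv:2610.41622, 2026.
\bibitem{maroti} M.~Mar\'oti. Tree on top of Maltsev. Manuscript, 2011.
\bibitem{opr} K.~Okrasa, M.~Piecyk, and P.~Rz\k{a}\.zewski. Full complexity classification of the list homomorphism problem for bounded-treewidth graphs. In {\em Proc. ESA}, 2020.
\bibitem{or} K.~Okrasa and P.~Rz\k{a}\.zewski. Fine-grained complexity of the graph homomorphism problem for bounded-treewidth graphs. {\em SIAM Journal on Computing}, 50(2):487--508, 2021.
\bibitem{openai} OpenAI. The exponential time hypothesis is false. Preprint, October 2026.
\bibitem{rosenberg} I.~G. Rosenberg. Minimal clones I: The five types. In {\em Lectures in Universal Algebra}, Colloq. Math. Soc. J\'anos Bolyai 43, pages 405--427. North-Holland, 1986.
\bibitem{schuler} R.~Schuler. An algorithm for the satisfiability problem of formulas in conjunctive normal form. {\em Journal of Algorithms}, 54(1):40--44, 2005.
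\bibitem{zhuk} D.~Zhuk. A proof of the CSP dichotomy conjecture. {\em Journal of the ACM}, 67(5), 2020.
\end{thebibliography}

\appendix
\bigskip
\noindent{\huge\bf Appendix}

\section{Additional Proofs for Section~\ref{sec:lower}}
\label{app:lower}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $h:A\to\{1,\dots,q\}$ be a projective factor. Choose positive integers $\alpha$ and $\beta$ with
\[
(q-\varepsilon)^\beta<2^\alpha\le q^\beta,
\]
which is possible when $\beta$ is large. Fix a surjection from $\{1,\dots,q\}^\beta$ to $\{0,1\}^\alpha$, so that a {\em block} of $\beta$ variables with $q$ values encodes $\alpha$ bits.

Consider a 3-CNF formula with a path decomposition of width $w$. Since the bags containing a variable form an interval, we can colour the variables with $w+1$ colours so that those in each bag have distinct colours. Divide the colours into $\gamma=\lceil(w+1)/\alpha\rceil$ groups of size at most $\alpha$. For each bag and each group, introduce a block with one bit for each colour in the group. This bit represents the variable of that colour in the bag, if there is one. For each group and each pair of consecutive bags, add a constraint on the two blocks requiring that bits representing the same variable agree. Express each clause by a constraint on at most three blocks of a bag that contains its variables. The resulting instance is satisfiable if and only if the formula is, and its relations have arity at most $3\beta$. Exchanging the blocks of one bag for those of the next, one group at a time, gives a path decomposition of width at most $\beta(\gamma+1)$.

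Now replace each relation $R$ by its coordinatewise preimage $h^{-1}(R)$, which preserves satisfiability. These finitely many preimages are closed under all idempotent polymorphisms of $\Gamma$. By Theorem~\ref{thm:galois}, they are pp-definable over $\Gamma$ together with the constant relations $\{(a)\}$, $a\in D$; the empty relation is a conjunction of two different constants. Substitute these definitions. The quantified variables of each definition can be placed in a fresh copy of a suitable bag, so the width grows by a constant.

To remove the constant relations, add a variable $z_a$ for each $a\in D$ to all bags. Add the constraint $R(z_{a_1},\dots,z_{a_r})$ for every $R\in\Gamma$ and $(a_1,\dots,a_r)\in R$, and replace each constraint $\{(a)\}(x)$ by $x=z_a$. In any solution, the values of the variables $z_a$ define a unary polymorphism of $\Gamma$. This map is bijective since $\Gamma$ is a core. Its inverse is one of its powers and hence also a polymorphism, and applying the inverse gives a solution with $z_a=a$ for all $a$. Satisfiability is thus preserved. Finally, remove the equality constraints by identifying variables. This does not increase the width, since the two variables of an equality share a bag.

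We have constructed an instance of $\CSP(\Gamma)$ with a path decomposition of width $\beta w/\alpha+O(1)$. An algorithm with base $q-\varepsilon$ would therefore solve 3-SAT with base $(q-\varepsilon)^{\beta/\alpha}<2$, contradicting the pw-SETH.
\end{proof}

\section{Additional Proofs for Section~\ref{sec:upper}}
\label{app:coclones}

\begin{proof}[Proof of Corollary~\ref{cor:coclones}]
The first claim follows by applying Theorem~\ref{thm:main} to the decomposition with a single bag. Let $\Gamma$ be a projective core over $D=\{1,\dots,d\}$. Its unary polymorphisms form a group $G$. If $f$ is any polymorphism and $\sigma(x)=f(x,\dots,x)$, then $\sigma^{-1}\circ f$ is idempotent and hence a projection. For every non-empty $R\subseteq D^r$, the relation
\[
\hat R=\{(\sigma(x_1),\dots,\sigma(x_r),\sigma(1),\dots,\sigma(d))\mid (x_1,\dots,x_r)\in R,\ \sigma\in G\}
\]
is thus closed under all polymorphisms, and belongs to $\Gamma$ by Theorem~\ref{thm:galois}. By replacing each $R$ with $\hat R$, and using the same $d$ new variables for the last $d$ arguments of every constraint, we can reduce any instance over $D$ to $\CSP(\Gamma)$. An $O^*((d-\varepsilon)^n)$ algorithm for $\CSP(\Gamma)$, with $0<\varepsilon\le1$, would therefore apply to all instances over $D$.

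Choose $\alpha$ and $\beta$ as in Appendix~\ref{app:lower} with $q=d$, and choose $\delta>0$ such that $2^\delta(d-\varepsilon)^{\beta/\alpha}<2$. Given a CNF formula with $n$ variables and $m$ clauses, let $k=\lceil\log_2(m+n+1)/\delta\rceil$. We use Schuler's branching rule~\cite{schuler}: as long as some clause has more than $k$ literals, either shorten it to its first $k$ literals, or set these literals to false and simplify. Each branch makes at most $m$ choices of the first kind and at most $n/k$ of the second kind. We therefore obtain at most $(m+n+1)^{n/k}\le2^{\delta n}$ formulas with clauses of length at most $k$, and the original formula is satisfiable if and only if one of them is.

In each of these formulas, encode the variables by $\lceil n/\alpha\rceil$ blocks. A clause becomes a relation with at most $d^{\beta k}=(m+n)^{O(1)}$ tuples. The total running time is $O^*(2^{\delta n}(d-\varepsilon)^{\beta n/\alpha})$, which contradicts the CNF-SETH. Hence ${\sf T}(\Gamma)\ge\log_2d$, and exhaustive search gives equality.
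\end{proof}

\end{document}
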